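# Parametric integer programming has exponent Θ(2ⁿ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kannan, and later Eisenbrand and Shmonin, showed that ∀∃ integer linear sentences can be decided in polynomial time in fixed dimension. We determine how the degree of this polynomial must grow. With $n$ existential variables, exponent $O(2^n)$ in the size of the constraint matrix is achievable, and exponent $o(2^n)$ would imply FPT = W[1]. The algorithm rests on a new flatness theorem: $2^n-1$ directions suffice for all lattice sections of a lattice-free convex body at once. We also prove that the Frobenius problem is W[1]-hard in the number of coins and NP-hard with logarithmically many coins. Finally, Resiliency Closest String requires doubly exponential time unless NP ⊆ SUBEXP.

## 1. Introduction

An instance of *parametric integer linear programming* (PILP) is a matrix $A\in\mathbb Z^{m\times n}$ and a rational polyhedron $Q\subseteq\mathbb R^{m+p}$. The question is whether

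$$\text{for every }(b,\alpha)\in Q\text{ with }\alpha\in\mathbb Z^p\text{ there is }x\in\mathbb Z^n\text{ with }Ax\le b .$$

A pair $(b,\alpha)$ with no such $x$ is a *counterexample*. Let $L$ be the input length, and let $2^\varphi$, with $\varphi\ge2$, bound the absolute values of the entries of $A$. Rational matrices reduce to this case by scaling rows. The letter $f$ denotes a computable function that may change between occurrences. Constants in $O(\cdot)$ are absolute.

### Previous results

Kannan [9] and Eisenbrand and Shmonin [7] proved that PILP is polynomial in fixed dimension. Crampton, Gutin, Koutecký and Watrigant [5] based their framework for resiliency problems on this result. They recorded the running time as

$$f(n,p)\,\varphi^{g_1(n,p)}\,m^{g_2(n,p)}\,L^{O(1)},$$

and deduced that PILP is fixed-parameter tractable (FPT) in $n+m+p$ when $A$ is written in unary. They raised two questions:

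1. Is the polynomial running time uniform in the dimension, and for which parameters is PILP FPT?
2. Does Resiliency Closest String have a single-exponential algorithm?

The algorithms of [7, 9] choose a flat direction separately at each node of Lenstra's branching tree. Their exponent bounds are therefore no better than the bound $n^{O(n)}$ on the size of that tree. Even the smaller trees of Reis and Rothvoss [17] are only bounded by $(\log n)^{O(n)}$. Bach, Eisenbrand, Rothvoss and Weismantel [1] gave a pseudopolynomial algorithm, with running time $(m2^\varphi)^{O(m^2)}$, for integer right-hand sides.

PILP contains the *Frobenius problem*: given coprime positive integers, called coins, find the largest integer that is not a nonnegative integer combination of them. This problem is NP-hard [16] and $\Sigma_2^P$-complete [13], by reductions that use polynomially many coins. Nguyen and Pak [15] proved hardness of integer sentences in fixed dimension, but with three quantifier blocks. The related high-multiplicity bin packing problem was recently shown to be FPT [10]. To our knowledge, no FPT algorithm had been found or excluded for the Frobenius problem, or for PILP with parameter $n+m+p$.

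### New results

**Theorem 1.** PILP can be decided in time $f(n,p)\,m^{2^n}\varphi^{2^{n+1}}L^{O(1)}$.

By binary search, the Frobenius number of $n$ coins can thus be computed in time $f(n)L^{2^{n+1}+O(1)}$. Both exponents in Theorem 1 have the optimal order of growth.

**Theorem 2.** Unless FPT = W[1], PILP has no algorithm with either of the following running times, for computable $g$:

- **(a)** $f(n,m,p)\,\varphi^{g(n,p)}L^{O(1)}$, where $g(n,p)=o(2^n)$ for each fixed $p$;
- **(b)** $f(n,p,\varphi)\,m^{g(n)}L^{O(1)}$, where $g(n)=o(2^n)$.

Theorem 1 rests on a geometric result. A *lattice flat* is a set $x+V$, where $x\in\mathbb Z^n$ and $V$ is a rational linear subspace, called its *direction space*. For a row vector $c$, let $w_c(X)=\sup_X cx-\inf_X cx$.

**Theorem 3 (simultaneous flatness).** There is a computable integer $W(n)$ with the following property. For every bounded open convex $K\subseteq\mathbb R^n$ without integer points, there is a set $C\subseteq\mathbb Z^n$ with $|C|\le2^n-1$ such that, for every lattice flat $F$ meeting $K$, some $c\in C$ is nonconstant on $F$ and satisfies $w_c(K\cap F)\le W(n)$.

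Hardness persists with one universal variable and few constraints. In $k$-SUM we are given $k$ nonempty lists $S_1,\dots,S_k$ of nonnegative integers and a target $\sigma$, in binary. We ask whether $\sigma\in S_1+\dots+S_k$. Let $\mathrm{SUBEXP}=\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{N^\varepsilon})$.

**Theorem 4.** Let $\ell=\lceil\log_2k\rceil$. Then $k$-SUM reduces in polynomial time to each of the following:

- **(a)** the complement of PILP with $p=1$, $n=3\ell+3$ and $m=8\ell+6$;
- **(b)** deciding whether the Frobenius number of at most $11\ell+14$ coins is at least a given integer.

Let $d$ be $n+m+p$ or the number of coins, respectively. Both problems are W[1]-hard in $d$, and NP-hard for $d=O(\log L)$. Neither can be solved in time $L^{2^{o(d)}}$ unless NP ⊆ SUBEXP.

In particular, the unary assumption in the main theorem of [5] cannot be removed unless FPT = W[1].

In *Resiliency Closest String* we are given $k$ strings of equal length, a radius and a budget. We ask whether, after every change of at most the budgeted number of symbols, some string lies within the given Hamming radius of all $k$ strings.

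**Theorem 5.** Resiliency Closest String over a three-letter alphabet is coNP-hard with $k=O(\log L)$. Hence it has no $2^{2^{o(k)}}L^{O(1)}$ algorithm unless NP ⊆ SUBEXP.

None of these results assumes the Exponential Time Hypothesis.

## 2. Standard tools

See [19] for the facts without another citation.

- **Flatness.** There is a computable integer $\omega=\omega(n)$ such that every nonempty bounded open convex $X\subseteq\mathbb R^j$, $1\le j\le n$, without integer points has $w_c(X)\le\omega$ for some nonzero $c\in\mathbb Z^j$.
- **Doignon–Bell–Scarf** [2, 6]. A linear system in $n$ variables with no integer solution has a subsystem of at most $2^n$ inequalities with no integer solution.
- **Small solutions.** If an integral system $Ax\le\beta$ has an integer solution, it has one with $\|x\|_\infty\le(n+1)\Delta$, where $\Delta$ bounds the absolute subdeterminants of $[A\ \beta]$.
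- **Lenstra** [11]. Mixed-integer feasibility with $r$ integer variables can be decided, and a solution found, in time $f(r)L^{O(1)}$.
- **Lattice bases.** Let $V$ be the common kernel of integer rows with $\psi$-bit entries. In polynomial time one finds a unimodular $U$ whose last $\dim V$ columns, denoted $U_V$, form a basis of $V\cap\mathbb Z^n$. The entries of $U$ and $U^{-1}$ have $n^{O(1)}\psi$ bits.

For the last fact, extend independent rows by unit vectors to a nonsingular matrix $G$. Let $GU$ be its lower triangular Hermite normal form, whose entries are at most $|\det G|$.

In particular, $V\cap\mathbb Z^n$ is a direct summand of $\mathbb Z^n$. Integer functionals on it extend to $\mathbb Z^n$, so flatness applies inside every lattice flat.

## 3. Proof of Theorem 3

We use the parity-and-midpoint idea familiar from the Doignon–Bell–Scarf theorem, applied to flats instead of points. All flats below are lattice flats meeting $K$, so they have positive dimension. Put

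$$\Omega=2^{2^n+n}\omega,\qquad T_j=2^{n-j}\Omega,\qquad W=T_1 .$$

Say that a set $C$ *$T$-handles* $F$ if some $c\in C$ is nonconstant on $F$ and has $w_c(K\cap F)\le T$.

We construct $\emptyset=C_{n+1}\subseteq C_n\subseteq\dots\subseteq C_1$ such that $|C_j\setminus C_{j+1}|\le2^{n-j}$ and $C_j$ $T_j$-handles every flat of dimension at least $j$. Then $C=C_1$ proves the theorem.

Suppose $C_{j+1}$ is given. Let $\mathcal S$ be the family of $j$-dimensional flats that it does not $T_j$-handle. The *type* of $F\in\mathcal S$ is the image of $F\cap\mathbb Z^n$ in $(\mathbb Z/2)^n$. By the direct summand property, a type has exactly $2^j$ elements.

**Step 1: there are few types.** Let $F,F'\in\mathcal S$ have intersecting types, and let $V,V'$ be their direction spaces. Then $G=\frac12(F+F')$ contains an integer point, so it is a lattice flat with direction space $V+V'$. By convexity,

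$$K\cap G\supseteq\tfrac12\big((K\cap F)+(K\cap F')\big),\qquad w_c(K\cap G)\ge\tfrac12\big(w_c(K\cap F)+w_c(K\cap F')\big).\tag{1}$$

Suppose $V\ne V'$. Then $\dim G>j$, so some $c\in C_{j+1}$ is nonconstant on $G$ and has $w_c(K\cap G)\le T_j/2$. This $c$ is nonconstant on $F$ or on $F'$, and by (1) it $T_j$-handles that flat. This is a contradiction.

Hence $V=V'$, and the two types are equal. Moreover, (1) shows that $G\in\mathcal S$. Distinct types are therefore disjoint, and there are at most $2^{n-j}$ of them.

**Step 2: choose one vector per type.** The flats of a type $\tau$ are parallel. There are finitely many, because $K$ is bounded. Choose one, $F_\tau$, that maximizes the $j$-dimensional volume of $K\cap F_\tau$, and call this volume $v_\tau$. It is positive because $K$ is open.

Choose any $c_\tau\in\mathbb Z^n$ that is nonconstant on $F_\tau$ and satisfies $w_{c_\tau}(K\cap F_\tau)\le4\omega$. Such a vector exists by flatness; the factor 4 is for later use. Add all the $c_\tau$ to obtain $C_j$.

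**Step 3: these vectors suffice.** Let $F\in\mathcal S$ have type $\tau$. Put $X=K\cap F_\tau$, $Y=K\cap F$ and $c=c_\tau$. If $w_c(Y)\le2^jw_c(X)$, stop.

Otherwise $Y$ contains $2^j+1$ points whose $c$-values differ pairwise by more than $w_c(X)$. So $X+Y$ contains $2^j+1$ disjoint translates of $X$. The flat $G=\frac12(F+F_\tau)$ belongs to $\mathcal S$, is parallel to $F$, and satisfies

$$\operatorname{vol}(K\cap G)\ge2^{-j}\operatorname{vol}(X+Y)>v_\tau .$$

Its type $\tau'$ therefore has $v_{\tau'}>v_\tau$. Replace $F$ by $G$ and repeat.

No type is visited twice, so we stop after fewer than $2^{n-j}$ replacements. By (1), each replacement shrinks every width by a factor of at most two. The final $c$ is thus nonconstant on the original $F$, and

$$w_c(K\cap F)\le2^{2^{n-j}-1}\cdot2^j\cdot4\omega\le\Omega\le T_j .\qquad∎$$

**Observation 6.** The direction space $V$ of each $F\in\mathcal S$ is the common kernel of a subset of $C_{j+1}$.

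*Proof.* Let $\hat V\supseteq V$ be the common kernel of the vectors in $C_{j+1}$ that vanish on $V$. If $\hat V\ne V$, some $c\in C_{j+1}$ $T_{j+1}$-handles $F+\hat V$. This $c$ does not vanish on $\hat V$, so it does not vanish on $V$. Hence it also handles $F$, a contradiction. ∎

## 4. Proof of Theorem 1

We guess only the set $C$ of Theorem 3. The rest of the branching tree is expressed by integer variables, which affect $f$ but not the exponent.

We first need a short list of candidate directions. The following is a variant of [7, Lemma 3.1], proved by dyadic rounding in the spirit of [4].

**Lemma 7.** Let $M\in\mathbb Z^{r\times j}$ have $\psi$-bit entries, with $j\le n$. In time $f(r,n)\psi^{j+O(1)}$ one can list at most $f(r,n)\psi^j$ nonzero integer vectors with this property: whenever $\beta\in\mathbb Z^r$ and $X=\{y:My<\beta\}$ is nonempty, bounded and without integer points, some listed $c'$ has $w_{c'}(X)\le4\omega$.

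*Proof.* Let $\Delta=j!\,2^{j\psi}$. Given $X$, take a nonzero integer $c$ with $w_c(X)\le\omega$. By LP duality, there are a nonsingular $j\times j$ submatrix $M_I$ and $\lambda\ge0$ with $c=\lambda M_I$ and $\sup_Xcy=\lambda\beta_I$. Hence

$$\sum_{i\in I}\lambda_i(\beta_i-M_iy)\le\omega\qquad\text{for all }y\in\overline X.\tag{2}$$

By Cramer's rule, each nonzero $\lambda_i$ is at least $1/\Delta$. For each $i$, some vertex of $\overline X$ has positive slack in row $i$, and this slack is at least $1/\Delta$. So (2) gives $\lambda_i\le\omega\Delta$.

Let $t_i$ be $\lambda_i$ rounded up to a power of two, with $t_i=0$ if $\lambda_i=0$. There are at most $f(r,n)\psi^j$ possible pairs $(I,t)$. For each pair, use Lenstra's algorithm to list one nonzero integer vector $c'=\lambda'M_I$ with $|\lambda'_i|\le t_i$ for all $i$, if one exists.

For the correct pair, $c$ itself qualifies, so some $c'$ is listed. Since $t_i\le2\lambda_i$, inequality (2) gives $|\lambda'\beta_I-c'y|\le2\omega$ on $X$. ∎

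The algorithm looks for a counterexample in four steps.

**Step 1: reduce to few rows and a bounded polytope.** Enumerate the at most $m^{2^n}$ sets $I$ of $\min(m,2^n)$ rows. By Doignon–Bell–Scarf, it suffices to find a counterexample for one of the subsystems $A_Ix\le b_I$.

Let $\Gamma=(n+1)(n+1)!\,2^{n\varphi}$. Introduce integer variables $R$ and $\beta_i$, for $i\in I$, subject to

$$\beta_i\le b_i<\beta_i+1,\qquad R\ge\Gamma,\qquad R\ge\pm\Gamma\beta_i.\tag{3}$$

By the small-solution bound, the subsystem has an integer solution exactly when

$$P=\{x:A_Ix\le\beta,\ \|x\|_\infty\le R\}=:\{x:\bar Ax\le\bar\beta\}$$

contains an integer point. The matrix $\bar A$ is known and has at most $2^n+2n$ rows. If $P$ has no integer point, then $K=\{x:\bar Ax<\bar\beta+\mathbf1\}$ contains $P$ and satisfies the hypotheses of Theorem 3.

**Step 2: enumerate the possible sets $C$.** For $j=n,\dots,1$, add at most $2^{n-j}$ vectors, trying all possibilities. Each vector is obtained as follows.

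1. Choose a subset of the vectors from earlier rounds whose common kernel $V$ has dimension $j$.
2. Choose $c'$ from the list of Lemma 7 for the matrix $\bar AU_V$.
3. Take $c=(0,c')U^{-1}$, so that $cU_V=c'$.

In lattice coordinates, a section $K\cap(x+V)$ is $\{y:\bar AU_Vy<\bar\beta+\mathbf1-\bar Ax\}$. By Observation 6 and Lemma 7, we can therefore follow the construction of Section 3. For every $\bar\beta$ such that $P$ has no integer point, some enumerated $C$ satisfies Theorem 3 for $K$.

Each of the $n$ rounds multiplies bit lengths by at most $f(n)$, so all entries have $f(n)\varphi$ bits. The number of sets enumerated is at most

$$\prod_{j=1}^n\big(f(n)\varphi^j\big)^{2^{n-j}}\le f(n)\,\varphi^{2^{n+1}-n-2}.$$

The enumeration takes time $f(n)\varphi^{2^{n+1}+O(1)}$.

**Step 3: express infeasibility by an existential formula.** Fix $C$. Let $V$ be the common kernel of a subset of $C$. We define, by recursion on $\dim V$, a formula $\Phi_V(x,\bar\beta)$ in integer variables. It says that one of the following holds.

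- $P\cap(x+V)=\emptyset$.
- For some $c\in C$ not vanishing on $V$, there is $u\in\mathbb Z^{\dim V}$ such that $x'=x+U_Vu$ satisfies
$$P\cap(x+V)\subseteq\{y:\ cx'<cy<cx'+(W+2)cv\}\quad\text{and}\quad\bigwedge_{i=1}^{W+1}\Phi_{V\cap\ker c}(x'+iv,\bar\beta).$$

Here $v\in V\cap\mathbb Z^n$ is a precomputed vector on which $c$ takes its least positive value.

*Soundness.* If $\Phi_V(x,\bar\beta)$ holds, then $P\cap(x+V)$ has no integer point. Indeed, in the second case such a point would lie on one of the flats $x'+iv+(V\cap\ker c)$. These are excluded by induction.

*Completeness.* Suppose $P$ has no integer point and $C$ satisfies Theorem 3 for $K$. We claim that $\Phi_V(x,\bar\beta)$ holds for all integer $x$. If $P\cap(x+V)\ne\emptyset$, take $c\in C$ that is nonconstant on $x+V$ and has width at most $W$ on this section. Choose $x'$ with

$$cx'<\min_{P\cap(x+V)}cy\le cx'+cv .$$

The inclusion holds because $cv\ge1$. The subformulas hold by induction.

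**Step 4: solve.** The emptiness and inclusion conditions concern real polyhedra with $f(n)$ inequalities. Fourier–Motzkin elimination turns each into a Boolean combination of $f(n)$ linear inequalities in the integer variables.

All existential quantifiers occur positively. So $\Phi_{\mathbb R^n}(0,\bar\beta)$ is equivalent to a disjunction of $f(n)$ linear systems in $\bar\beta$ and $f(n)$ further existential integer variables. To each system add (3), $(b,\alpha)\in Q$ and $\alpha\in\mathbb Z^p$. Lenstra's algorithm decides the result in time $f(n,p)L^{O(1)}$.

Strict inequalities cause no difficulty. Those in integer variables alone are scaled and shifted by one. In (3), use $b_i\le\beta_i+1-\varepsilon$ with $\varepsilon=2^{-L^{O(1)}}$. Once the integer variables are fixed, the largest feasible $\varepsilon$ is the value of an LP with integral right-hand side. If this value is positive, it is at least the inverse of a subdeterminant.

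By soundness and completeness, a counterexample exists exactly when one of these programs is feasible. Multiplying the numbers of choices gives the stated running time. ∎

## 5. Encoding sumsets by infeasibility

Nguyen and Pak [15] introduced the idea of storing data in the residues of continued-fraction convergents. We use a simple form of it. We then exploit the fact that $\log_2k$ existential bits can select any one of $k$ digits of a number.

**Lemma 8.** Given odd integers $s_1,\dots,s_N$ and a power of two $\mu\ge2$, one can compute in polynomial time integers $a$, $B$ and $1=q_0<q_1<\dots<q_N<B$ with the following properties. First, $q_i\equiv s_i$ for $i\ge1$, and $B\equiv1\pmod\mu$. Second, for every integer $0\le q<B$, the six linear inequalities

$$1\le q'\le q-1,\qquad|q'a-r'B|\le qa-rB,\qquad|q'a-r'B|\le(r+1)B-qa\tag{4}$$

have an integer solution $(q',r,r')$ exactly when $q\notin\mathcal D:=\{0,q_0,\dots,q_N\}$. In that case they have a solution in $[0,B]^3$.

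*Proof.* Put $s_{N+1}=1$, $(q_{-1},p_{-1})=(0,1)$ and $(q_0,p_0)=(1,0)$. For $i=1,\dots,N+1$, define

$$(q_i,p_i)=a_i(q_{i-1},p_{i-1})+(q_{i-2},p_{i-2}),$$

choosing $a_i\in[2,\mu+1]$ so that $q_i\equiv s_i\pmod\mu$. This is possible because $q_{i-1}$ is odd. Let $B=q_{N+1}$ and $a=p_{N+1}$.

Write $\|t\|$ for the distance from $t$ to $B\mathbb Z$. System (4) is solvable exactly when some $1\le q'<q$ has $\|q'a\|\le\|qa\|$. Since $0\le a<B$, we can then take $r,r'\in[0,B]$.

We have $q_ip_{i+1}-p_iq_{i+1}=(-1)^i$. The numbers $\epsilon_i=(-1)^i(q_ia-p_iB)$ satisfy

$$\epsilon_{N+1}=0,\qquad\epsilon_N=1,\qquad\epsilon_{-1}=B,\qquad\epsilon_{i-1}=a_{i+1}\epsilon_i+\epsilon_{i+1}.$$

Hence $B/2\ge\epsilon_0>\dots>\epsilon_N>0$, and $\|q_ia\|=\epsilon_i$ for $0\le i\le N$.

Let $0\le i\le N$, $1\le q<q_{i+1}$ and $r\in\mathbb Z$. Write $(q,r)=u(q_i,p_i)+v(q_{i+1},p_{i+1})$ with integers $u,v$. The range of $q$ forces $u\ne0$ and $uv\le0$. Therefore

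$$|qa-rB|=|u|\epsilon_i+|v|\epsilon_{i+1}\ge\epsilon_i .$$

So (4) is unsolvable for $q=q_1,\dots,q_N$, and it is solvable with $q'=q_i$ whenever $q_i<q<q_{i+1}$. It is trivially unsolvable for $q=0,1$. ∎

For $\chi\in\{0,1\}^\ell$, let $\delta_i(\chi)$ be the Hamming distance from $\chi$ to the binary expansion of $i$. This is an affine function of $\chi$.

**Proposition 9.** Let $k=2^\ell$, and let $S_1,\dots,S_k\subseteq\{0,\dots,T\}$ be nonempty. In polynomial time one can compute integers $\mu,T_0,Y$ and a system $Ax\le b+yb'$ with the following property. For every integer $0\le\sigma\le kT$, these are equivalent:

- $\sigma\in S_1+\dots+S_k$;
- for some integer $z$, the number $y=T_0+2\sigma+\mu z$ lies in $[0,Y)$ and the system has no integer solution.

The system can be given either of two forms:

1. $\ell+5$ variables and $O(k)$ rows;
2. $3\ell+3$ variables and $8\ell+6$ rows. If this system is solvable for an integer $y\in[0,Y)$, it has a solution with all entries in $[0,Y]$.

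*Proof.* Let $H=2k(T+1)$. Replace each $s\in S_i$ by the odd number $\hat s=1+2s+H(k+1)^{i-1}$, and put

$$T_0=k+H\sum_{i=1}^k(k+1)^{i-1}.$$

Consider $k$ numbers, each equal to $0$, $1$ or some $\hat s$. Their remainders modulo $H$ sum to less than $H$, and also $k+2\sigma<H$. By uniqueness of base-$(k+1)$ expansions, they sum to $T_0+2\sigma$ exactly when one comes from each list and the original entries sum to $\sigma$.

Let $\mu$ be the least power of two exceeding $k\max\hat s+T_0+2kT$. Apply Lemma 8 to all the $\hat s$, and put $Y=B^k$. Since $B\equiv1\pmod\mu$, every $y\in[0,Y)$ is congruent modulo $\mu$ to the sum of its $k$ base-$B$ digits. Thus $\sigma$ lies in the sumset exactly when some $y\in[0,Y)$ with $y\equiv T_0+2\sigma\pmod\mu$ has all its digits in $\mathcal D$.

It remains to express "$q$ is some digit of $y$" and to append (4).

*Form 1.* Use integer variables $\chi\in\{0,1\}^\ell$, $h$ and $q$. Require $0\le q\le B-1$ and, for all $0\le i<k$,

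$$-Y^2\delta_i(\chi)\le y-(hB+q)B^i\le B^i-1+Y^2\delta_i(\chi).$$

For the index $i$ selected by $\chi$, this says $hB+q=\lfloor y/B^i\rfloor$. The rows for the other indices then hold automatically.

*Form 2.* Put $y_\ell=y$. For $t=\ell,\dots,1$, let $E_t=B^{2^{t-1}}$ and introduce integer variables $\chi_t,h_t,y_{t-1}$. With the abbreviation $\rho_t=y_t-E_th_t$, require

$$0\le\chi_t\le1,\quad0\le\rho_t\le E_t-1,\quad|y_{t-1}-\rho_t|\le E_t\chi_t,\quad|y_{t-1}-h_t|\le E_t(1-\chi_t).$$

These eight rows say that $y_{t-1}$ is either the lower or the upper half of the digits of $y_t$. Take $q=y_0$. ∎

## 6. Proof of Theorem 2

We reduce from the W[1]-complete problem of finding a clique of size $\kappa$ in a graph on $\{1,\dots,N\}$. By adding vertices adjacent to everything, we may assume that $\kappa\ge2$ is a power of two.

Let $s$ be a power of two, to be chosen from $\kappa$, and put $k=\kappa s$. We store the graph in $Q$ and keep $A$ small. Separating the two sizes in this way follows the strategy of Chen et al. [3].

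**(a)** Let $\pi_1,\dots,\pi_s$ be the first $s$ primes exceeding $N^{2/s}$. By Bertrand's postulate, each is at most $2^{s+1}N^{2/s}$. Their product $\Pi$ exceeds $N^2$. Let $e_i$ be congruent to $1$ modulo $\pi_i$ and to $0$ modulo the other primes. Put $\Lambda=s\Pi$.

For $1\le j\le\kappa$ and $1\le i\le s$, form the list

$$S_{j,i}=\big\{(e_it\bmod\Pi)\,\Lambda^{2j-2}+(e_it^2\bmod\Pi)\,\Lambda^{2j-1}:\ 0\le t<\pi_i\big\}.$$

Adding one entry from each list causes no carries in base $\Lambda$. By the Chinese remainder theorem, the digits $u_1,u_1',\dots,u_\kappa,u'_\kappa$ of the sum satisfy $u_j'\equiv u_j^2\pmod\Pi$. Moreover, every vector of residues $(u_j\bmod\Pi)_j$ occurs.

Apply Form 1 of Proposition 9 with $T=\Lambda^{2\kappa}$. We use $p=4\kappa+1$ universal integer variables, namely $z$ and

$$1\le v_j\le N,\qquad0\le v_j'\le N^2,\qquad0\le h_j,h'_j\le s-1\qquad(1\le j\le\kappa).$$

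Let $\sigma$ be the number with base-$\Lambda$ digits $u_j=v_j+\Pi h_j$ and $u'_j=v_j'+\Pi h_j'$. Let $y=T_0+2\sigma+\mu z$. Both are affine in the universal variables.

The polyhedron $Q$ imposes the bounds above, requires $0\le y\le Y-1$, and sets the right-hand side to $b+yb'$. For all $i<j$ and all ordered pairs $(a,a')$ of equal or nonadjacent vertices, it also requires

$$(v_i'-2av_i+a^2)+(v_j'-2a'v_j+a'^2)\ge1.\tag{5}$$

In a counterexample, $\sigma$ lies in the sumset. Since $\Pi>N^2$, this gives $v_j'=v_j^2$. Then (5) says $(v_i,v_j)\ne(a,a')$, so the $v_j$ form a clique. Conversely, every clique gives such a $\sigma$, and hence a counterexample.

The instance satisfies

$$2^n=32\kappa s,\qquad m=O(\kappa s),\qquad\varphi\le f(\kappa,s)\,(N^{2/s}\log N)^{O(1)},\qquad L\le f(\kappa,s)N^{O(1)} .$$

Since $p$ does not depend on $s$, we can compute from $\kappa$ a value of $s$ with $g(n,p)\le s$. The assumed algorithm then runs in time $f(\kappa)N^{O(1)}(\log N)^{O(s)}\le f(\kappa)N^{O(1)}$. So FPT = W[1].

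**(b)** Let $D=\lceil N^{1/s}\rceil$. Add isolated vertices so that the vertex set is $\{0,\dots,D-1\}^s$, which has size at most $2^sN$. A $\kappa$-tuple of vertices consists of $k$ digits.

Use universal integer variables $t_i\in[0,D-1]$ and $t_i'$, for $0\le i<k$. For $0\le a<D$, define the affine forms

$$\lambda_{i,a}=t_i'-2at_i+a^2=(t_i'-t_i^2)+(t_i-a)^2 .$$

In $Q$, require $\lambda_{i,a}\ge0$ for all $i,a$, so that $t_i'\ge t_i^2$. For every two positions in the tuple and every pair of equal or nonadjacent vertices, require that the corresponding $2s$ forms sum to at least $1$, as in (5).

The existential system has $n=\log_2k$ variables $\chi\in\{0,1\}^n$ and the rows $\lambda_{i,a}\ge1-\delta_i(\chi)$ for all $i,a$. It is solvable exactly when $t_i'>t_i^2$ for some $i$. So counterexamples correspond to cliques.

The matrix has entries $0,\pm1$ and $m=kD+2n$ rows. Choose $s$ with $g(n)\le s$. Then $m^{g(n)}\le f(\kappa)N$, and again FPT = W[1]. ∎

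## 7. Proof of Theorem 4

**(a)** Pad the instance with lists $\{0\}$ until $k=2^\ell$. Let $T$ bound $\sigma$ and all list entries, and apply Form 2 of Proposition 9. Since $T_0+2\sigma<\mu<Y$, the admissible values of $z$ form a nonempty range $0\le z<Z$. The $k$-SUM instance is positive exactly when the following sentence is false:

$$\forall z\in\{0,\dots,Z-1\}\quad\exists x\in\mathbb Z^n:\quad Ax\le b+(T_0+2\sigma+\mu z)\,b'.\tag{6}$$

**(b)** We turn (6) into a Frobenius instance with at most $n+m+5=11\ell+14$ coins.

*Aggregation into one equation.* This step is standard. Witnesses for (6) can be taken in $[0,Y]^n$. Add $m$ slack variables, and one more variable that brings the sum of all variables, including $z$, to a sufficiently large constant $N_0$. We obtain a system

$$E\xi=e,\qquad\mathbf1^{\mathsf T}\xi=N_0,\qquad\xi\in\mathbb Z_{\ge0}^{\nu},\qquad\nu=n+m+2 .$$

For $0\le z<Z$, it has a solution with $\xi_1=z$ exactly when $z$ has a witness in (6).

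Let $E'=N_0E-e\mathbf1^{\mathsf T}$, with rows $E_i'$. Choose an integer $\theta>N_0\max|E'_{ij}|$ and put $\gamma=\sum_i\theta^iE_i'$. When $\mathbf1^{\mathsf T}\xi=N_0$, we have $|E_i'\xi|<\theta$, so $\gamma\xi=0$ is equivalent to $E\xi=e$.

Choose an integer $\Theta>(N_0+1)\|\gamma\|_\infty$. Put $w=\gamma+\Theta\mathbf1^{\mathsf T}>0$ and $t=\Theta N_0$. For $\xi\in\mathbb Z^\nu_{\ge0}$, the equation $w\xi=t$ forces $\mathbf1^{\mathsf T}\xi=N_0$. It is therefore equivalent to the whole system. All these numbers can be chosen with polynomial length.

*The coins.* Put $M=Z(t+1)$, $D=t+Z$ and $X=DtM$. Take the coins

$$c_1=w_1(1+DM)+t+1,\qquad c_j=w_j(1+DM)\quad(2\le j\le\nu),$$

$$M,\qquad1+(D+1)M,\qquad t+1+M .$$

Their greatest common divisor is $1$. Use them with multiplicities $\xi_1,\dots,\xi_\nu,\eta_0,\eta_1,\eta_2$, in this order, and write $\rho=w\xi+\eta_1$. The total value is

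$$\rho+(t+1)(\xi_1+\eta_2)+M(D\rho+\eta_0+\eta_1+\eta_2).\tag{7}$$

Since $M$ is a coin, the Frobenius number is less than $X$ exactly when all of the $M$ consecutive integers

$$X+r+(t+1)z\qquad(0\le r\le t,\ \ 0\le z<Z)$$

are representable.

If $r<t$, such an integer is always representable. Take $\xi=0$, $\eta_1=r$, $\eta_2=z$ and $\eta_0=D(t-r)-r-z\ge0$.

Now let $r=t$. The integer is less than $M(Dt+1)$, so any representation (7) has $D\rho+\eta_0+\eta_1+\eta_2\le Dt$. In particular $\rho\le t$. Reducing modulo $t+1$ gives $\rho=t$. Hence all $\eta_i$ vanish, $w\xi=t$ and $\xi_1=z$. Conversely, every such $\xi$ gives a representation.

So the Frobenius number is less than $X$ exactly when (6) is true.

**Consequences.** Subset Sum with $k$ items is $k$-SUM with lists $\{0,a_i\}$. This gives NP-hardness with $d=O(\log k)=O(\log L)$. An $L^{2^{o(d)}}$ algorithm would solve Subset Sum instances of length $N$ in time $2^{N^{o(1)}}$, which implies NP ⊆ SUBEXP.

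W[1]-hardness follows from the standard reduction of $\kappa$-Clique on $\{1,\dots,N\}$ to $k$-SUM with $k=\kappa+\binom\kappa2$. Use one base-$(2N+1)$ digit for each ordered pair $(i,j)$ of distinct positions. In list $i$, a vertex $v$ contributes $v$ to every digit $(i,j)$. In the list for $i<j$, an oriented edge $(u,v)$ contributes $N-u$ to digit $(i,j)$ and $N-v$ to digit $(j,i)$. The target has every digit equal to $N$. ∎

## 8. Proof of Theorem 5

We reduce from 2-colourability of 3-uniform hypergraphs, which is NP-complete [12]. Let the vertex set $X$ have size $N\ge4$. The constructed instance will be resilient exactly when every colouring $X\to\{1,2\}$ has a monochromatic edge. As in [18], strings encode linear inequalities. The additional work is to make the encoding withstand arbitrary changes.

### The core

The *core* has $c$ columns:

- one for each vertex;
- auxiliary columns $\gamma_{E,a}$, for each edge $E$ and $a\in\{1,2\}$;
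- auxiliary columns $e_{i,a}$, for $i\in\{1,2,3\}$ and $a\in\{1,2\}$;
- auxiliary columns $\zeta_1,\zeta_2$.

A *core word* $s$ has symbols $0,1,2$ in vertex columns and $0,1$ in auxiliary columns. We name the auxiliary symbols after their columns. Put

$$\xi_{x,a}=[s_x=a],\qquad\nu_a=\sum_x\xi_{x,a},\qquad e_a=\sum_ie_{i,a},\qquad\gamma_a=\sum_E\gamma_{E,a},$$

and let $\nu=\nu_1+\nu_2$ and $e=e_1+e_2$.

In polynomial time, compute $O(\log N)$ maps $\psi:X\to\{1,2\}$ that realize all 16 patterns on every four vertices [14]. Consider the following inequalities, for all $a$, $i$ and $\psi$:

- **(A)** $e_a-\nu_a\le0$ and $\nu-e\le0$.
- **(B)** $\nu-e+e_{i,a}-\gamma_a\le0$ and $\nu-e+\gamma_1+\gamma_2\le1$.
- **(C)** $\sum_{(E,a):\,a\in\psi(E)}\gamma_{E,a}-\sum_x\xi_{x,\psi(x)}\le0$.
- **(D)** $-\nu_1-\zeta_1-\zeta_2\le-1$, $\ -\nu_2+\zeta_1\le0$ and $-\nu_2+\zeta_2\le0$.

**Claim.** A colouring $\chi$ has a monochromatic edge exactly when some core word with $s_x\in\{0,\chi(x)\}$ for all $x$ satisfies (A)–(D).

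*Proof.* Suppose the edge $E$ has colour $a$. Set $s_x=a$ on $E$, $\gamma_{E,a}=e_{1,a}=e_{2,a}=e_{3,a}=1$ and $\zeta_1=a-1$. Set everything else to $0$. All the inequalities hold.

Conversely, (D) gives $\nu\ge1$, and (A) gives $e_a=\nu_a$. Then (B) gives $\nu_a\le3\gamma_a$ and $\gamma_1+\gamma_2\le1$. So exactly one $\gamma_{E,a}$ equals $1$, and $S=\{x:s_x\ne0\}$ consists of at most three vertices, all of colour $a$. If some $x\in E$ were not in $S$, a map with $\psi(x)=a$ and $\psi=3-a$ on $S$ would violate (C). Hence $E=S$. ∎

Let $f_1,f_2,f_3$ be the core words that are zero except that $(\zeta_1,\zeta_2)$ equals $(0,0)$, $(1,0)$ and $(0,1)$, respectively. The word $f_i$ violates only the $i$-th inequality of (D), and violates it by one.

Each left-hand side above equals $\operatorname{dist}(s,\rho)-\operatorname{dist}(0,\rho)$ for a suitable ternary word $\rho$. Indeed, the symbols $0,1,2$ of $\rho$ contribute $\xi_{x,1}+\xi_{x,2}$, $-\xi_{x,1}$, $-\xi_{x,2}$ in a vertex column. In an auxiliary column they give the coefficients $1,-1,0$. So each inequality reads $\operatorname{dist}(s,\rho)\le t_\rho$, with $-1\le t_\rho\le c+1$.

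### The strings

Add $60c$ *padding* columns and $11c$ *helper* columns. Set the radius to $d=36c$, which is half the length, and the budget to $N$.

Each inequality gives an *ordinary* string. It equals $\rho$ on the core and $2$ on all helper columns. On the padding it has $25c-t_\rho$ twos and is otherwise zero. Let $R_1,R_2,R_3$ be the strings for (D). Place their twos so that $R_i$ equals $2$ throughout the $i$-th third of the padding.

Two *special* strings $u,v$ have the symbols $(0,0)$ in vertex columns, $(1,0)$ in half of the padding columns, and $(0,1)$ everywhere else. In total there are $O(\log N)$ strings.

A string with core $s$, zero padding and helper symbols in $\{0,1\}$ has distance

$$d+\operatorname{dist}(s,\rho)-t_\rho\tag{8}$$

from the ordinary string for $\rho$.

### A proper colouring defeats the instance

Given a proper colouring $\chi$, change $u_x$ to $\chi(x)$ for every vertex $x$. Now $u$ and $v$ differ in all $2d$ columns, so any string within distance $d$ of both agrees with one of them in every column. Setting its padding to zero increases no distance to an ordinary string. If it were within distance $d$ of all ordinary strings, then by (8) its core would satisfy (A)–(D). This contradicts the Claim.

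### Otherwise the instance is resilient

Suppose there is no proper colouring. Consider any set of at most $N$ changes, and let $u',v'$ be the changed special strings. Let $r$ be the number of vertex columns in which neither special string was changed. In each other vertex column, *mark* one change to a special string. At most $r$ changes remain unmarked.

Choose a core word as follows.

- If $r=0$, the marked changes define a colouring. Take the core word supplied by the Claim.
- If $r\ge1$, say that an unmarked change *harms* $R_i$ if it lies in $R_i$, or if it lies in a special string at a padding column where $R_i$ originally has $0$. Each change harms at most two of $R_1,R_2,R_3$. So some $R_i$ is harmed at most $r-1$ times. Take $f_i$.

Extend this word by zeros, and modify it in three steps.

1. Wherever it agrees with neither $u'$ nor $v'$, replace its symbol by that of $u'$. Each such column contains an unmarked change to a special string. The distances to $u'$ and $v'$ now sum to $\operatorname{dist}(u',v')\le2d-r$.
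2. Put $2$ in $r$ unchanged helper columns. The sum of the two special distances is now at most $2d$, and every ordinary distance drops by $r$.
3. Set the remaining unchanged helper columns to $0$ or $1$ so that the two special distances differ by at most one. There are at least $9c$ such columns, and the imbalance from all other columns is at most $c+2N\le3c$.

Both special distances are now at most $d$.

Compared with (8), each unmarked change raises the distance to an ordinary string by at most one, either directly or through step 1. Step 2 compensates for this. So every ordinary string whose inequality is satisfied by the chosen core word is within distance $d$.

This leaves $R_i$ when the core is $f_i$, where (8) equals $d+1$. The initial word disagrees with $R_i$ in every core and helper column. So only changes that harm $R_i$ can raise this distance. It is therefore at most $(d+1)+(r-1)-r=d$.

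### Normalization

The formulation in [5] considers only matrices in which the symbols of each column are named in order of frequency. To meet this convention, let $k_0$ be the number of strings. Append $2k_0$ copies of the string for $e_1-\nu_1\le0$ and $4k_0$ copies of the string for $\nu-e\le0$.

In every vertex column, the frequencies of $0,1,2$ now decrease strictly, both before and after the colouring attack. Rename the symbols in the other columns as required. The argument above is unaffected, and there are still $O(\log N)$ strings.

Finally, a $2^{2^{o(k)}}L^{O(1)}$ algorithm would decide hypergraph 2-colourability in time $2^{N^{o(1)}}$. ∎

## 9. What remains open

Theorem 1 optimizes the exponents, but its factor $f(n,p)$ is very large. For the Frobenius problem alone, Theorems 1 and 4 do not determine the exact growth of the exponent. For Resiliency Closest String we prove only a lower bound, and the binary alphabet remains open.
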